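\documentclass{amsart}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}

\newcommand{\NN}{\mathbb N}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\cO}{\mathcal O}
\newcommand{\eps}{\epsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\SO}{\operatorname{SO}}

\title[Klein meets Conway]{Klein meets Conway: constructing free Kleinian groups with non-computable limit sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
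The usual way to draw the limit set of a Kleinian group is to apply longer and longer words in the generators to a point, and to stop when the picture looks finished. We show that there may be no way to tell when to stop, and no other method that does better. We construct a free group of finite rank, generated by integer matrices in $\SO(4,1)$, whose limit set in the $3$-sphere is not Turing computable: drawing it is equivalent to solving the Halting Problem. The dimension is optimal. In hyperbolic $3$-space, every finitely generated discrete group with computable generators has a computable limit set.
\end{abstract}

\maketitle

\section{Introduction}

Limit sets of Kleinian groups are among the oldest fractals in mathematics. Fricke and Klein had them drawn by hand, and their modern study has gone together with computer experiment \cite{MSW}. The input for such an experiment could hardly be simpler: it is a finite list of matrices. They generate a discrete group $\Gamma$ of isometries of the hyperbolic space $\HH^d$, and the orbits of $\Gamma$ accumulate on a compact subset $\Lambda(\Gamma)$ of the sphere at infinity $S^{d-1}$.

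The basic drawing method is just as simple. One picks a point $y\in\Lambda(\Gamma)$, for instance a fixed point of a generator of infinite order, and plots the finite set
\begin{equation}\label{eq:words}
\Lambda_N=\{\gamma(y):\ \gamma\text{ is a word of length at most }N\text{ in the generators}\}.
\end{equation}
Every plotted point is correct, and the sets $\Lambda_N$ converge to $\Lambda(\Gamma)$. The difficulty lies in the part of the screen that stays blank. A blank disk may be a true hole in the limit set, or it may be waiting for a very long word. For particular classes of groups there are refined algorithms, see e.g.\ \cite{MPR,MSW}. This leaves a basic question:

\medskip
\centerline{\emph{Can the limit set of every finitely generated Kleinian group be drawn}}
\centerline{\emph{to any prescribed accuracy, given the generators exactly?}}
\medskip

On the other side of Sullivan's dictionary between Kleinian groups and rational maps, the answer has been known for twenty years. Braverman and Yampolsky showed that the Julia set of $z^2+c$ can be non-computable \cite{BY06}, even when the number $c$ is computable \cite{BY-book}. Their parameters come from an infinite sequence of perturbations of a map with a Siegel disk. As far as we know, the question for limit sets has not been answered.

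We answer it in every dimension. For $d\le 3$ the answer is yes. This is a short consequence of Ahlfors' finiteness theorem, and it means that the classical Kleinian groups have nothing like a non-computable Siegel disk. Our main result is that the answer becomes no as soon as $d=4$. We construct a group $\Gamma$ such that:
\begin{enumerate}
\item $\Gamma$ is free of finite rank, and its generators are $5\times 5$ matrices with \emph{integer} entries;
\item no algorithm computes $\Lambda(\Gamma)\subset S^3$.
\end{enumerate}
No information is hidden in the digits of a parameter here, nor in the relations of the group. The mechanism can be seen in the picture itself. There is an explicit sequence of round balls in $S^3$, and the $k$-th ball meets the limit set exactly when the $k$-th Turing machine halts.

Undecidability has appeared in this area before, in other forms. Kapovich \cite{Kap16} proved that discreteness of a two-generator subgroup of $\PSL_2(\CC)$ is undecidable in the Blum--Shub--Smale model, which is a statement about a family of groups and not about a single one. The Rips construction \cite{Rips} gives finitely generated subgroups of hyperbolic groups with unsolvable membership problem. These subgroups are normal, so their limit sets are those of the ambient groups and do not record the undecidability. Recently Dular \cite{Dular} and Ray \cite{Ray} constructed surface groups and free groups acting on hyperbolic spaces of large dimension with no Cannon--Thurston map. Those papers do not concern computability.

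Our construction uses three earlier ideas. Kapovich and Potyagailo \cite{KP} combined fibre subgroups of hyperbolic $3$-manifolds inside $\HH^4$ to show that Ahlfors' finiteness theorem fails there; see also the survey \cite{Kap08}. Rubinstein and Wang \cite{RW} glued fibres along boundary tori with mismatched multiplicities to obtain non-separable surfaces, and Sun \cite{Sun} carried this over to mixed $3$-manifolds and to arithmetic hyperbolic manifolds of dimension at least four. Conway \cite{Con} showed that multiplying an integer by a fraction which depends only on its residue class is a universal form of computation. We observe that the mismatch of multiplicities performs exactly this multiplication. We then add one inversion, which carries the outcome of the computation into the limit set.

\section{Preliminaries}

\subsection*{Pictures and computability of compact sets}

We recall the few notions we need, and refer to \cite{BY-book} for background. A real or complex number is \emph{computable} if a Turing machine can approximate it by rationals to any requested precision. A matrix is computable if its entries are. A set $K\subset\NN$ is \emph{computably enumerable} if there is a machine which halts on input $k$ exactly when $k\in K$. The Halting Problem is such a set, and it is not decidable.

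We give the unit sphere $S^{d-1}\subset\RR^d$ the Euclidean distance. Points with rational coordinates are dense in it.

\begin{definition}\label{def:comp}
A non-empty compact set $\Lambda\subset S^{d-1}$ is \emph{computable} if there is a Turing machine which, given a rational point $y\in S^{d-1}$ and $k\in\NN$, outputs a rational number within $2^{-k}$ of $\dist(y,\Lambda)$. The empty set is also regarded as computable.
\end{definition}

It is equivalent to ask for a machine which, given $k$, outputs a finite set of rational points at Hausdorff distance less than $2^{-k}$ from $\Lambda$. Such a set is a picture of $\Lambda$ with pixels of size $2^{-k}$. The machine may be designed specially for $\Lambda$, and its running time is not restricted.

\subsection*{Limit sets of Kleinian groups and the statement of the main result}

The isometry group of $\HH^d$ is the group $\operatorname{O}^+(d,1)$ of matrices preserving the form $x_1^2+\dots+x_d^2-x_{d+1}^2$ and the upper half of its light cone. It acts on $S^{d-1}$ as the full group of M\"obius transformations. We write $\SO^+(d,1;\ZZ)$ for the subgroup of integer matrices of determinant one.

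A \emph{Kleinian group} is a discrete subgroup $\Gamma<\operatorname{O}^+(d,1)$. Its \emph{limit set} $\Lambda(\Gamma)$ is the set of accumulation points in $S^{d-1}$ of an orbit in $\HH^d$. The group is \emph{non-elementary} if $\Lambda(\Gamma)$ has more than two points. We use the following standard facts (see e.g.\ \cite{Rat}):
\begin{itemize}
\item[(L1)] Every closed $\Gamma$-invariant subset of $S^{d-1}$ with at least two points contains $\Lambda(\Gamma)$. If $\Gamma$ is non-elementary, the orbit of each point of $\Lambda(\Gamma)$ is dense in $\Lambda(\Gamma)$.
\item[(L2)] A subgroup of finite index has the same limit set as $\Gamma$. If $\Gamma$ is non-elementary, so does every infinite normal subgroup.
\end{itemize}

\medskip
\noindent\textbf{Main Theorem.} \emph{
\begin{itemize}
\item[(a)] There is a free subgroup of finite rank in $\SO^+(4,1;\ZZ)$ whose limit set is not computable. Computing this limit set is Turing equivalent to solving the Halting Problem.
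\item[(b)] If $d\le 3$, then every Kleinian group in $\operatorname{O}^+(d,1)$ generated by finitely many computable matrices has a computable limit set.
\end{itemize}}
\medskip

The inclusion $\HH^4\subset\HH^d$ extends part (a) to every $d\ge 4$.

\section{Proof of the Main Theorem}

Most of the work is in part (a). We first build a group $G$ and a round ball $D$ whose $G$-translates are pairwise disjoint or equal. For a subgroup $H<G$, adding the inversion in $\partial D$ puts limit points into some of these translates and leaves the others empty. We then choose $H$ so that telling the two kinds apart solves the Halting Problem. Part (b) is proved in \S\ref{sec:three}.

\subsection{The geometric setting}\label{sec:setting}

We identify $S^3$ with $\RR^3\cup\{\infty\}$ by stereographic projection, and write $\RR^3=\CC\times\RR$. The sphere $\Pi=(\CC\times\{0\})\cup\{\infty\}$ separates the open upper half-space $U$ from the open lower half-space $U^-$. The group $\PSL_2(\CC)$ acts on $S^3$ by M\"obius transformations preserving $\Pi$, $U$ and $U^-$, and $U$ serves as a model of $\HH^3$. Balls are open and round, and half-spaces count as balls.

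We will use the ping-pong argument in the following form.

\begin{lemma}\label{lem:pp}
Let $\mathcal F$ be a family of pairwise disjoint balls in $S^3$, and let $x$ lie outside the closure of each of them. Let $A_1,\dots,A_k\in\mathcal F$ with $k\ge1$ and $A_j\ne A_{j+1}$, and let $\iota_j$ be the inversion in $\partial A_j$. Then $\iota_1\cdots\iota_k(x)\in A_1$.
\end{lemma}

\begin{proof}
The inversion $\iota_j$ maps the complement of $\overline{A_j}$ onto $A_j$. This complement contains $x$ and every other ball of $\mathcal F$. Apply the inversions one at a time.
\end{proof}

Our building block is the complement of the Borromean rings. Let $\cO=\ZZ[\sqrt{-1}]$ be the ring of Gaussian integers. The next proposition collects known facts: see \cite[\S9.2]{MR} for (1) and \cite{Thu} for (3).

\begin{prop}\label{prop:borr}
Let $M_0$ be the exterior of the Borromean rings and $C_0=\pi_1(M_0)$.
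\begin{enumerate}
\item The interior of $M_0$ is $U/C_0$, where $C_0$ is a torsion-free subgroup of finite index in $\PSL_2(\cO)$. It has three cusps.
\item The abelianization $\phi=(\phi_1,\phi_2,\phi_3):C_0\to\ZZ^3$ maps the group of the $i$-th cusp onto the $i$-th coordinate axis.
\item If $b_1,b_2,b_3$ are non-zero integers, then $b_1\phi_1+b_2\phi_2+b_3\phi_3$ is induced by a fibration of $M_0$ over the circle.
\end{enumerate}
\end{prop}

Items (2) and (3) are easy to see if one views $M_0$ as the $3$-torus with neighbourhoods of three disjoint circles removed, one parallel to each axis. A linear map from the torus to the circle with non-zero coefficients is transverse to all three.

The parabolic fixed points belonging to each cusp are Gaussian rationals or $\infty$, and they are dense in $\Pi$. Choose non-collinear points $p_1,p_2,p_3\in\QQ(\sqrt{-1})$, one for each cusp. Let $z_*$ and $\varrho$ be the centre and radius of the circle through them. Then $z_*\in\QQ(\sqrt{-1})$ and $\varrho^2\in\QQ$.

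Let $B_i$ be the ball with centre $(p_i,\eps)$ and radius $\eps$. It is a horoball in $U$ based at $p_i$. We fix $\eps<\varrho$ so that $1/\eps$ is an integer, $p_i/\eps\in\cO$ for all $i$, and the horoballs $cB_i$, for $c\in C_0$ and $i=1,2,3$, are pairwise equal or have disjoint closures. The last condition holds for all small $\eps$.

Put $\eta=\varrho^2/\eps>\varrho$, and let $D$ be the ball with centre $o=(z_*,\eta)$ and radius $\sqrt{\eta^2-\varrho^2}$. Its closure is a compact subset of $U$. Since
\[
\varrho^2+(\eta-\eps)^2=(\eta^2-\varrho^2)+\eps^2,
\]
the sphere $\partial D$ is orthogonal to each $\partial B_i$. We denote by $s_i$ the inversion in $\partial B_i$ and by $r$ the inversion in $\partial D$. Thus
\begin{equation}\label{eq:commute}
s_iD=D\quad\text{and}\quad s_ir=rs_i\qquad(i=1,2,3).
\end{equation}

\begin{lemma}\label{lem:C}
There is a subgroup $C<C_0$ of finite index with the following properties, where $T_i$ denotes the stabilizer of $p_i$ in $C$:
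\begin{enumerate}
\item $cD\cap D=\emptyset$ for all $c\in C\setminus\{1\}$;
\item $cB_i\cap D=\emptyset$ for all $c\in C\setminus T_i$;
\item the group generated by $C,s_1,s_2,s_3,r$ has a subgroup of finite index contained in $\SO^+(4,1;\ZZ)$. In particular it is discrete.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $C_0(N)$ consist of the elements of $C_0$ congruent to $\pm1$ modulo $N$. Only finitely many $c\in C_0$ satisfy $cD\cap D\neq\emptyset$, so $C_0(N)$ has property (1) for large $N$.

Only finitely many horoballs $gB_i\ne B_i$, with $g\in C_0$, meet $D$. Fix one of them, and let $\xi\in\cO^2$ be a primitive vector representing $p_i$. Suppose $cB_i=gB_i$ with $c\in C_0(N)$. Then $c\xi$ and $g\xi$ differ by a unit, so $N$ divides $\det(\xi,g\xi)$. This determinant is non-zero, because $gp_i\ne p_i$. Hence $C_0(N)$ has property (2) for large $N$.

For (3), write the form of signature $(4,1)$ as $|x|^2-uv$, where $x=(x_1,x_2,x_3)$, $u=x_5-x_4$ and $v=x_5+x_4$. In the coordinates $(x,u,v)$, a point $y\in\RR^3$ corresponds to the null line through $(y,1,|y|^2)$. The inversion in the sphere with centre $a$ and radius $\rho$ is the reflection in the vector
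\[
e(a,\rho)=(a,1,|a|^2-\rho^2),\qquad\text{and}\qquad 2\langle e(a,\rho),e(a',\rho')\rangle=\rho^2+\rho'^2-|a-a'|^2 .
\]
Let $e_i$ be the vector of $\partial B_i$ divided by $\eps$, and let $e_4$ be the vector of $\partial D$. These four vectors are rational. For distinct $i,j\le3$,
\[
\langle e_i,e_i\rangle=1,\qquad 2\langle e_i,e_j\rangle=2-|p_i-p_j|^2/\eps^2\in\ZZ,\qquad\langle e_i,e_4\rangle=0 .
\]
The balls $B_i$ have disjoint closures, so $\langle e_i,e_j\rangle<-1$, and the Gram determinant of $e_1,e_2,e_3$ is negative. As $\langle e_4,e_4\rangle>0$, the form is non-degenerate on the span of $e_1,\dots,e_4$. Let $e_5$ be a non-zero rational vector orthogonal to this span. The lattice $L=\ZZ e_1\oplus\dots\oplus\ZZ e_5$ is preserved by $s_1,s_2,s_3$ and $r$.

Any two lattices in $\QQ^5$ are commensurable, so a group which preserves one of them has a subgroup of finite index preserving the other. The group $\PSL_2(\cO)$ preserves the lattice of integer vectors $(x,u,v)$, as one checks on the generators $z\mapsto z+1$, $z\mapsto z+\sqrt{-1}$, $z\mapsto -z$ and $z\mapsto-1/z$. So the stabilizer $C$ of $L$ in $C_0(N)$ has finite index in $C_0$. The group in (3) preserves $L$, and therefore has a subgroup of finite index which preserves $\ZZ^5$ and has determinant one.
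\end{proof}

We fix such a subgroup $C$, and set
\[
G=\langle C,s_1,s_2,s_3\rangle,\qquad P=\langle s_1,s_2,s_3\rangle .
\]

\begin{lemma}\label{lem:G}
\begin{enumerate}
\item $G$ is obtained from $C$ by adding the generators $s_1,s_2,s_3$ subject only to the relations $s_i^2=1$ and $s_it=ts_i$ for $t\in T_i$. The group $P$ is the free product of the three groups $\langle s_i\rangle$.
\item For every $g\in G$ we have $gD\subset U$. If $g\in P$ then $gD=D$, and otherwise $gD\cap D=\emptyset$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathcal B$ be the family of balls $cB_i$ with $c\in C$. It is indexed by the disjoint union of the sets $C/T_i$. The abstract group described in (1) is the semidirect product $W\rtimes C$, where $W$ is the free product of groups of order two indexed by $\mathcal B$. It maps onto $G$. By Lemma~\ref{lem:pp}, an element $wc$ with $w\ne1$ sends $U^-$ into a ball of $\mathcal B$, and these balls lie in $U$. So the map is injective, which proves (1).

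Regard $D$ as a Poincar\'e ball. Then $s_1,s_2,s_3$ act on it as the reflections in three disjoint hyperbolic planes, which bound the convex region
\[
D_0=D\setminus(\overline{B_1}\cup\overline{B_2}\cup\overline{B_3}).
\]
Hence the $P$-translates of $D_0$ form a dense open subset of $D$. By Lemma~\ref{lem:C}(2), the set $D_0$ misses the closure of every ball of $\mathcal B$, and so does $cD_0$ for each $c\in C$. Lemma~\ref{lem:pp} now shows that $wcD_0$ lies in the union of the balls of $\mathcal B$ whenever $w\ne1$.

It follows that every $G$-translate of $D_0$ lies in $U$. So the open set $gD$ lies in $\overline U$, and hence in $U$. If $gD$ meets $D$, then $gpD_0$ meets $p'D_0$ for some $p,p'\in P$. Write $p'^{-1}gp=wc$. Since $wcD_0$ meets $D_0$, we get $w=1$, and then $c=1$ by Lemma~\ref{lem:C}(1). Thus $g\in P$. Finally, $P$ preserves $D$ by \eqref{eq:commute}.
\end{proof}

The next lemma converts a question about double cosets into a question about the picture. Recall that $o$ is the centre of $D$.

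\begin{lemma}\label{lem:key}
Let $H<G$ be a subgroup such that $H\cap P=\{1\}$ and $H$ contains an infinite normal subgroup of $C$. Let $\Gamma=\langle H,r\rangle$. Then $\Gamma$ is the free product $H*\langle r\rangle$, and for every $c\in C$:
\begin{enumerate}
\item if $c\in HP$, then $c(o)\in\Lambda(\Gamma)$;
\item if $c\notin HP$, then $cD\cap\Lambda(\Gamma)=\emptyset$.
\end{enumerate}
\end{lemma}

\begin{proof}
The group $\Gamma$ is discrete by Lemma~\ref{lem:C}(3). By Lemma~\ref{lem:G}(2), the balls $hD$, $h\in H$, are pairwise disjoint and lie in $U$. Each element of $H*\langle r\rangle$ has the form $wh$, where $h\in H$ and $w$ is a reduced word in the involutions $h'rh'^{-1}$, $h'\in H$. These involutions act as the inversions in the spheres $\partial(h'D)$. Let $x\in U^-$. The point $h(x)$ lies outside the closure of each $h'D$, because $h^{-1}h'D\subset U$. If $w\neq1$, Lemma~\ref{lem:pp} gives $wh(x)\in U$, so $wh$ is not the identity. Hence $\Gamma=H*\langle r\rangle$.

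(1) Let $c=hp$ with $h\in H$ and $p\in P$. By \eqref{eq:commute}, $crc^{-1}=hrh^{-1}\in\Gamma$. The limit set of $C$ is $\Pi$, so (L2) gives $\Pi\subset\Lambda(\Gamma)$. In particular $c(\infty)\in\Lambda(\Gamma)$. Its image under $crc^{-1}$ is $cr(\infty)=c(o)$.

(2) Let $c\notin HP$ and $h\in H$. By Lemma~\ref{lem:G}(2), the ball $hcD$ lies in $U$ and is disjoint from all the balls $h'D$. For $w\ne1$, Lemma~\ref{lem:pp} shows that $whcD$ lies in one of the balls $h'D$, so again in $U$. Thus the union of all $\Gamma$-translates of $cD$ is an invariant open subset of $U$. Its complement is closed, invariant and contains $U^-$. By (L1) this complement contains $\Lambda(\Gamma)$.
\end{proof}

\subsection{Constructing Non-Computable Limit Sets}

We will define $H$ as the stabilizer of a point $x_0$ in a right $G$-set. The condition $c\in HP$ then says that $x_0c$ can be reached from $x_0$ by applying $s_1,s_2,s_3$. We arrange for these three involutions to run a program.

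\subsubsection{Conway's construction}

A \emph{Conway map} is given by a modulus $m\geq1$, integers $j_1,\dots,j_J$ in distinct classes modulo $m$, where $J\geq1$, and positive rationals $a_1,\dots,a_J$ such that all $a_\nu j_\nu$ and $a_\nu m$ are integers. It is the partially defined map $f$ from $\ZZ$ to $\ZZ$ with
\[
f(n)=a_\nu n\quad\text{for }n\equiv j_\nu\pmod m .
\]
The following is Conway's encoding \cite{Con} of register machines. We include the short proof in order to have the exact form that we need.

\begin{prop}\label{prop:conway}
For every computably enumerable $K\subset\NN$ there are a Conway map $f$ and positive integers $n_0,n_1$ such that $f$ is undefined at $n_0$, and the $f$-orbit of $2^kn_1$ reaches $n_0$ if and only if $k\in K$.
\end{prop}

\begin{proof}
By \cite{Min}, there is a register machine which, started with $k$ in its first register and $0$ in the others, halts if and only if $k\in K$. Each non-halting state carries one instruction. It either increments a register and passes to a given state, or tests a register, decrements it if it is positive, and passes to a state determined by the test. We may assume that there is a single halting state, distinct from the initial one, and that the machine empties all registers before entering it.

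Assign distinct primes $\pi_q$ to the states and $\rho_j$ to the registers, with $\rho_1=2$. Let $m$ be the product of all these primes. Encode the state $q$ with register contents $R_j$ by the number $\pi_q\prod\rho_j^{R_j}$. We define $f$ on each class modulo $m$ that is divisible by exactly one state prime $\pi_q$, provided $q$ is not the halting state. The class tells us $q$ and which registers are empty, so it determines the next step. That step multiplies the code by a fraction of the form
\[
\pi_{q'}\rho_j/\pi_q,\qquad \pi_{q'}/(\pi_q\rho_j)\qquad\text{or}\qquad \pi_{q'}/\pi_q .
\]
The denominator divides $m$ and every member of the class, so we obtain a Conway map. Take for $n_0$ and $n_1$ the primes of the halting and the initial state.
\end{proof}

Let $\mathcal G_f$ be the graph with vertex set $\ZZ$ and one unoriented edge joining $n$ to $f(n)$ for each $n$ in the domain of $f$. Each vertex has at most one successor, and $n_0$ has none. Therefore
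\begin{equation}\label{eq:tree}
\begin{gathered}
\text{the component of $n_0$ in $\mathcal G_f$ is a tree, and its vertices}\\
\text{are the integers whose $f$-orbits reach $n_0$.}
\end{gathered}
\end{equation}

\subsubsection{Running the program on fibres}

Let $N_i\ge1$ be defined by $\phi_i(T_i)=N_i\ZZ$, and let $\tau_i=\phi_i/N_i$. Then $\tau_i(T_i)=\ZZ$, and $\tau_i(T_j)=0$ for $j\ne i$ by Proposition~\ref{prop:borr}(2). For an integer $k\geq1$ consider the homomorphism
\[
\chi^{k}=\tau_1+\tau_2+k\tau_3:\ C\longrightarrow\QQ .
\]
Its image is an infinite cyclic group containing $\ZZ$. The group $C$ acts transitively on this image by $x\cdot c=x+\chi^k(c)$. The subgroups $T_1$ and $T_2$ translate by integers, and $T_3$ translates by multiples of $k$.

\medskip
\noindent\textbf{Example.} Take the two $C$-sets given by $\chi^2$ and $\chi^3$. The map $2t\mapsto3t$ from the even integers of the first to the multiples of $3$ in the second commutes with $T_3$. By Lemma~\ref{lem:G}(1), nothing more is required of $s_3$, so we may let $s_3$ act by this map and its inverse. Applying $s_3$ then multiplies an even number by $3/2$. In the same way, $s_1$ and $s_2$ can copy an integer from one such set to another without changing it.
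\medskip

Now fix $f$ and $n_0$ as in Proposition~\ref{prop:conway}. For $\nu=1,\dots,J$ put
\[
k_{2\nu-1}=m,\qquad k_{2\nu}=a_\nu m .
\]
For $l=1,\dots,2J$ write $\chi_l=\chi^{k_l}$ and $X_l=\{l\}\times\chi_l(C)$, with the action of $C$ just described. Let $X$ be the union of the sets $X_l$. We define three partial involutions of $X$ by the following exchanges, in which $n$ runs over the integers:
\begin{align*}
\sigma_1&:\ (l,n)\leftrightarrow(l+1,n), && l\text{ odd};\\
\sigma_2&:\ (l,n)\leftrightarrow(l+1,n), && l\text{ even},\ l<2J;\\
\sigma_3&:\ (2\nu-1,n)\leftrightarrow(2\nu,a_\nu n), && 1\le\nu\le J,\ n\equiv j_\nu\!\!\pmod m .
\end{align*}
The domain of $\sigma_i$ is a union of $T_i$-orbits. The map $\sigma_i$ commutes with $T_i$ and exchanges these orbits in pairs, preserving none of them. For $\sigma_3$ this is the reason for our choice of the numbers $k_l$: a shift of $n$ by $m$ shifts $a_\nu n$ by $a_\nu m$.

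We extend these partial involutions in the freest possible way. Put $X^0=X$, and let $s_i$ act as $\sigma_i$ where the latter is defined. Suppose that the $C$-set $X^e$ has been constructed. For each $i$, and each $T_i$-orbit $O\subset X^e$ on which $s_i$ is not yet defined, add a new copy of the induced $C$-set
\[
O\times_{T_i}C=(O\times C)\big/\big((xt,c)\sim(x,tc),\ t\in T_i\big),
\]
and let $s_i$ exchange each $x\in O$ with the class of $(x,1)$. Call the resulting set $X^{e+1}$. On the union $\widehat X$ of all the $X^e$, each $s_i$ is an involution which commutes with $T_i$ and preserves no $T_i$-orbit. By Lemma~\ref{lem:G}(1), $\widehat X$ is a right $G$-set. It is transitive, since $\sigma_1$ and $\sigma_2$ link all the $X_l$ and every new $C$-orbit is linked to an older one. We set
\[
x_0=(1,n_0),\qquad H=\{g\in G:\ x_0g=x_0\}.
\]

\begin{lemma}\label{lem:orbit}
We have $H\cap P=\{1\}$. For $n\in\ZZ$, the point $(1,n)$ lies in $x_0P$ if and only if the $f$-orbit of $n$ reaches $n_0$.
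\end{lemma}

\begin{proof}
Consider the graph on $\widehat X$ with one edge, labelled $i$, for each pair $\{x,xs_i\}$. Its components are the $P$-orbits. A point of $X^{e+1}\setminus X^e$ is joined to $X^e$ by at most one edge, and all its other edges lead to $X^{e+2}\setminus X^{e+1}$. So the component of $x_0$ is obtained by attaching trees to its component in the graph of $\sigma_1,\sigma_2,\sigma_3$ on $X$.

In the latter graph, only points $(l,n)$ with $n\in\ZZ$ have edges. The edges labelled $1$ and $2$ form the disjoint paths $(1,n),(2,n),\dots,(2J,n)$. If we collapse each such path to the point $n$, the edges labelled $3$ become exactly the edges of $\mathcal G_f$. By \eqref{eq:tree}, the component of $x_0$ is a tree, and it contains $(1,n)$ exactly when the orbit of $n$ reaches $n_0$. A non-empty reduced word in $s_1,s_2,s_3$ traces a path without backtracking in this tree, so it cannot fix $x_0$.
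\end{proof}

\begin{lemma}\label{lem:free}
The group $H$ is free of finite rank, and $H\cap C$ is an infinite normal subgroup of $C$.
\end{lemma}

\begin{proof}
Let $M$ be the finite cover of $M_0$ with fundamental group $C$, and let $\partial_i$ be its boundary torus corresponding to $T_i$. By Proposition~\ref{prop:borr}(3), a positive multiple of $\chi_l$ is induced by a fibration of $M$. Hence $\ker\chi_l$ is the fundamental group of a compact connected fibre $F_l$, and the corresponding infinite cyclic cover of $M$ is $F_l\times\RR$. The boundary components of this cover lying over $\partial_i$ correspond to the $T_i$-orbits in $X_l$. So these orbits are in bijection with the boundary circles of $F_l$ on $\partial_i$, and the stabilizer of a point in such an orbit is the fundamental group of the circle. In particular $H\cap C=\ker\chi_1$ is infinite and normal in $C$.

By Lemma~\ref{lem:G}(1), $G$ is the fundamental group of a tripod of groups, with central vertex group $C$, edge groups $T_i$, and outer vertex groups $T_i\times\langle s_i\rangle$. By Bass--Serre theory \cite[I.5.4]{Ser}, $H$ is the fundamental group of the following graph of groups. Its vertices are the orbits in $\widehat X$ of $C$ and of the groups $T_i\times\langle s_i\rangle$. Its edges are the orbits of the groups $T_i$. Each orbit carries the stabilizer of one of its points.

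An orbit of $T_i\times\langle s_i\rangle$ consists of two $T_i$-orbits exchanged by $s_i$. It gives a vertex of valence two whose group equals both edge groups, and we erase this vertex. The remaining vertices are the $C$-orbits, and the edges are the exchanged pairs of $T_i$-orbits.

Each added orbit $O\times_{T_i}C$ is joined to the earlier ones by a single edge. The stabilizer in $C$ of the class of $(x,1)$ is the stabilizer of $x$ in $T_i$, so the group of the new vertex equals the group of that edge. Adding such vertices does not change the fundamental group. Hence $H$ is the fundamental group of the finite graph of groups with vertex groups $\pi_1(F_1),\dots,\pi_1(F_{2J})$ and one edge for each pair of orbits exchanged by some $\sigma_i$.

Each such edge identifies the groups of two boundary circles, and no circle is used twice. So $H$ is the fundamental group of the compact connected surface obtained by gluing the $F_l$ along these pairs of circles. This surface has non-empty boundary, because $\sigma_2$ is not defined anywhere on $X_1$. Thus $H$ is free of finite rank.
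\end{proof}

\subsubsection{Proof of the main result}

\begin{theorem}\label{thm:K}
For every computably enumerable set $K\subset\NN$ there are a free subgroup $\Gamma_K<\SO^+(4,1;\ZZ)$ of finite rank, and computable sequences of rational points $y_k\in S^3$ and rational numbers $\delta_k>0$, such that
\[
\dist(y_k,\Lambda(\Gamma_K))=0\ \text{ if }k\in K,\qquad \dist(y_k,\Lambda(\Gamma_K))\ge\delta_k\ \text{ if }k\notin K .
\]
\end{theorem}

\begin{proof}
Take $f,n_0,n_1$ from Proposition~\ref{prop:conway}, construct $H$ as above, and let $\Gamma=\langle H,r\rangle$. By Lemmas~\ref{lem:orbit} and~\ref{lem:free}, the hypotheses of Lemma~\ref{lem:key} hold. So $\Gamma=H*\langle r\rangle$, and its subgroup $H*rHr$ of index two is free of finite rank. Let $\Gamma_K$ be the intersection of this subgroup with $\SO^+(4,1;\ZZ)$. It has finite index in $\Gamma$ by Lemma~\ref{lem:C}(3). Hence it is free of finite rank, and $\Lambda(\Gamma_K)=\Lambda(\Gamma)$ by (L2).

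Choose $t\in T_1$ with $\tau_1(t)=1$, and put
\[
c_k=t^{\,2^kn_1-n_0},\qquad\text{so that}\qquad x_0c_k=(1,2^kn_1).
\]
By Lemma~\ref{lem:orbit} and Proposition~\ref{prop:conway},
\[
c_k\in HP\iff x_0c_k\in x_0P\iff k\in K .
\]
Let $y_k=c_k(o)$. This is a rational point of the ball $c_kD$. The matrix $c_k$ can be computed from $k$, and hence so can $y_k$ and a rational $\delta_k>0$ such that the $\delta_k$-neighbourhood of $y_k$ lies in $c_kD$. Lemma~\ref{lem:key} gives the two alternatives.
\end{proof}

\begin{proof}[Proof of the Main Theorem, part (a)]
Let $K$ be the Halting Problem and $\Lambda=\Lambda(\Gamma_K)$. An approximation of $\dist(y_k,\Lambda)$ with error less than $\delta_k/3$ decides whether $k\in K$. So $\Lambda$ is not computable, and any oracle for its distance function solves the Halting Problem.

Conversely, $\Lambda$ contains $\Pi$, and so by (L1) it is the closure of the $\Gamma_K$-orbit of the rational point $\infty$. For rational $y$ and $\delta$, the inequality $\dist(y,\Lambda)<\delta$ holds exactly when a search through this orbit finds a point at distance less than $\delta$ from $y$. An oracle for the Halting Problem tells us whether the search ends, and so allows us to compute $\dist(y,\Lambda)$.
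\end{proof}

In particular, the drawing method described in the Introduction has no stopping rule.

\begin{cor}
Let $\Gamma$ be the group of part (a), and form the sets $\Lambda_N$ of \eqref{eq:words} from any finite symmetric generating set and the point $y=\infty$. Let $N(k)$ be the least $N$ for which $\Lambda_N$ is $2^{-k}$-dense in $\Lambda(\Gamma)$. Then $N(k)$ is not bounded above by any computable function.
\end{cor}

\begin{proof}
If $b(k)\ge N(k)$ were computable, the finite sets $\Lambda_{b(k)}$ would be computable approximations of $\Lambda(\Gamma)$ with error at most $2^{-k}$.
\end{proof}

\subsection{Dimension three}\label{sec:three}

We use Ahlfors' finiteness theorem, together with his description of the punctures, in the following form \cite{Ahl}.

\begin{theorem}\label{thm:ahlfors}
Let $\Gamma<\PSL_2(\CC)$ be a finitely generated, torsion-free, non-elementary Kleinian group, and let $\Omega$ be the complement of its limit set. Then $\Omega/\Gamma$ is a finite union of compact Riemann surfaces, each with finitely many punctures. For each puncture there is a parabolic element $\gamma\in\Gamma$ with the following property. In a M\"obius coordinate in which $\gamma(z)=z+1$, the half-plane $\{\operatorname{Im}z>b\}$ lies in $\Omega$ for all large $b$, and projects onto a punctured neighbourhood of the puncture.
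\end{theorem}

\begin{proof}[Proof of the Main Theorem, part (b)]
It suffices to treat $d=3$. By Selberg's lemma and (L2), we may pass to a torsion-free subgroup of finite index in $\PSL_2(\CC)$. It is again generated by finitely many computable matrices. The fixed points of each non-trivial element are computable. If $\Gamma$ is elementary, its limit set is empty or consists of the fixed points of one element, and we are done.

Suppose that $\Gamma$ is non-elementary, and let $y_0$ be a fixed point of a non-trivial element. By (L1), the orbit of $y_0$ is a computable sequence which is dense in $\Lambda(\Gamma)$. It gives upper bounds converging to $\dist(y,\Lambda(\Gamma))$, uniformly in the rational point $y$.

For lower bounds, apply Theorem~\ref{thm:ahlfors}. For each puncture, the coordinate $z$ can be chosen computable, since $\gamma$ is computable, and $b$ can be chosen to be an integer. The corresponding half-plane is then a round disk in $\Omega$ with computable centre and radius. The part of $\Omega/\Gamma$ not covered by the projections of these finitely many disks is compact. So it is covered by the projections of finitely many further disks in $\Omega$ with rational centres and radii.

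We include this finite list of disks in the program. Their $\Gamma$-translates form a computable sequence of open disks with union $\Omega$. By compactness, the closed disk of radius $\delta$ about $y$ misses $\Lambda(\Gamma)$ if and only if finitely many of these translates cover it, and when this is so a finite search confirms it. This gives lower bounds converging to $\dist(y,\Lambda(\Gamma))$, starting from the trivial bound $0$. We run the two procedures until the bounds differ by less than $2^{-k}$.
\end{proof}

\section{Conclusion}

In hyperbolic $3$-space, the holes in a limit set come in finitely many families, and a program can carry one certificate for each family. In hyperbolic $4$-space, a single free group of integer matrices can have infinitely many candidate holes, each standing for one run of a universal machine. Which of them are really empty cannot be determined by any algorithm. The threshold for computability of limit sets is thus the same as the threshold for Ahlfors' finiteness theorem.

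Two questions are left open by our construction. The group $\Gamma_K$ contains parabolic elements, and they are essential to the way it multiplies. We do not know whether a free group in $\SO^+(4,1)$ with computable generators and no parabolic elements can have a non-computable limit set. Also, part (b) gives no bound on the running time. It would be interesting to know how hard the limit set of a classical Kleinian group can be to draw.

\end{document}
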